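# Endo-classes and germs of characters of $\mathrm{GL}_m(D)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a nonarchimedean local field. We give a closed formula for the local character expansion of every irreducible representation of $\mathrm{GL}_n(F)$, and of every discrete series representation of an inner form, in terms of endo-classes and level zero data. The same formula computes the Shalika germs at every regular semisimple element of $\mathfrak{gl}_n(F)$. There is no restriction on the characteristic or the residual characteristic of $F$.

## Introduction

Howe [Ho] showed that, near the identity, the character of an irreducible representation $\pi$ of $\mathrm{GL}_n(F)$ is a combination $\sum_\lambda c_\lambda(\pi)\operatorname{tr}\pi_\lambda$. Here $\lambda$ runs over the partitions of $n$, and $\pi_\lambda$ is induced from the trivial character of a parabolic subgroup of type $\lambda$. The integers $c_\lambda(\pi)$ contain the formal degree and the wave front set, and they govern the dimensions of spaces of fixed vectors. Howe's theorem does not say what they are. In this article we compute all of them from the theory of types [BK] and endo-classes [BH, BSS].

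We record the coefficients in the symmetric function $g(\pi)=\sum_\lambda c_\lambda(\pi)h_\lambda$, called the *germ* of $\pi$. To an element $\beta$ of a finite extension of $F$ we attach an explicit endomorphism $\Phi_\beta$ of the ring of symmetric functions. It is a composite of operators given by determinants, one for each jump of $\beta$.

**Theorem** (see Theorem 1.2). *Let $\pi$ be an irreducible representation of $\mathrm{GL}_n(F)$ containing a simple character attached to $\beta$, and let $\mathsf K(\pi)$ be its level zero part. Then $g(\pi)=\Phi_\beta(\operatorname{ch}\mathsf K(\pi))$.*

Every irreducible representation is induced from representations of this kind, and germs are multiplicative. We also obtain the dimension of the fixed vectors of every Moy–Prasad subgroup of positive level. The invariance of endo-classes under the Jacquet–Langlands correspondence, conjectured in [BSS] and proved by Dotto [Do], carries the formula to inner forms.

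**Theorem** (see Theorem 1.5). *Let $\beta\in\mathfrak{gl}_n(F)$ generate a field of degree $n$. The Shalika germs at $\beta$ are the coefficients of $\Phi_\beta(h_1)$.*

In the tamely ramified case, Waldspurger [Wa] gave an algorithm for the Shalika germs, and Murnaghan [Mu] related them to the $c_\lambda(\pi)$. Kivinen and Tsai [KT] turned the algorithm into a formula. The idea of expressing the answer as a composite of endomorphisms of the ring of symmetric functions is theirs. These works depend on towers of tamely ramified subfields. Wildly ramified representations and elements, which occur when the residual characteristic is at most $n$, have no such towers. For them, to our knowledge, only particular coefficients (such as the formal degree [SiZ]) and particular families had been computed. We have not seen the determinants of paragraph 3.1 before, even in the tame case. Our proofs do not use the tame results.

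The proof has three steps.

In section 2 we isolate the linear relations satisfied by the multiplicities of minimal $K$-types as the point of the building and the level vary. We show that their nilpotent solutions are parametrized by symmetric functions. This is an elementary relative of the homogeneity theorems of Waldspurger and DeBacker [DB].

In section 3 we solve the relations across one jump. The main ingredient is a factorization, by slopes, of Haar measure on matrices.

In section 4 we show that the multiplicities of the extensions of a simple character, suitably normalized, satisfy the same relations on the building of the centralizer. This replaces descent to a tame subfield. Section 5 then climbs a defining sequence for $\beta$.

## Notation

We write $\mathcal O$, $\mathfrak p$, $\varpi$, $\mathbf k$, $q$ and $v$ for the ring of integers, its maximal ideal, a uniformizer, the residue field, its cardinality and the normalized valuation of $F$. We fix a character $\psi$ of $F$ trivial on $\mathfrak p$ but not on $\mathcal O$. Representations are smooth and complex.

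Let $\Lambda=\mathbb C[h_1,h_2,\dots]$ be the ring of symmetric functions, with $h_k$ of degree $k$. We put $h_0=1$, $h_k=0$ for $k<0$, and $h_\lambda=\prod h_{\lambda_i}$. Set
$$\mathbf h(w)=\sum_k(-w)^kh_k,\qquad \mathbf h(w)^{-1}=\sum_k \mathrm{st}_k\,w^k,$$
so that $\mathrm{st}_k$ is the elementary symmetric function. Let $\varepsilon:\Lambda\to\mathbb C$ be the homomorphism with $\varepsilon(h_1)=1$ and $\varepsilon(h_k)=0$ for $k\geqslant2$.

We put $(a;q)_m=\prod_{i=0}^{m-1}(1-aq^i)$ and $\exp_q(t)=\sum_m t^m/(q;q)_m$. We will use the formal identities
$$\exp_q(qt)=(1-t)\exp_q(t),\qquad \prod_{\zeta^f=1}\exp_q(\zeta t)=\exp_{q^f}(t^f),\qquad \sum_m\frac{(a;q)_m}{(q;q)_m}t^m=\frac{\exp_q(t)}{\exp_q(at)} .$$

## 1. Statement of the main results

**1.1.** Let $D$ be a central division $F$-algebra and $\pi$ a representation of finite length of $\mathrm{GL}_m(D)$. There are unique integers $c_\lambda(\pi)$, indexed by the partitions of $m$, such that $\pi$ and $\sum c_\lambda(\pi)\pi_\lambda$ have the same restriction to a small enough open subgroup [Ho, HV]. We set $g(\pi)=\sum c_\lambda(\pi)h_\lambda$. If $\pi$ is an irreducible cuspidal representation of $\mathrm{GL}_n(F)$, then $\varepsilon(g(\pi))=1$ [Ho, Ro].

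Similarly, on unipotent elements, the character of a representation $\rho$ of a finite general linear group agrees with a unique combination $\sum a_\lambda\operatorname{Ind}_{P_\lambda}1$. We set $\operatorname{ch}\rho=\sum a_\lambda h_\lambda$.

**1.2.** Let $e\geqslant1$ and $d$ be coprime integers. Let $\mathcal W(e,d)$ be the set of $m=(m_0,\dots,m_{e-1})\in\mathbb Z^e$ with sum $0$ such that $i\mapsto i+dm_i$ is a permutation of $\mathbb Z/e$. Let $\operatorname{sgn}(m)$ be the sign of this permutation.

**Definition 1.1.** For $f\geqslant1$, the ring endomorphisms $\mathsf R^q_{d/e}$ and $\mathsf U^q_{f,d}$ of $\Lambda$ are defined by the finite sums
$$\mathsf R^q_{d/e}(h_k)=\sum_{m\in\mathcal W(e,d)}\operatorname{sgn}(m)\,q^{\sum_i(dm_i^2+2im_i)/2e}\prod_{i}h_{k+m_i},$$
$$\mathsf U^q_{f,d}(h_k)=\sum_{m\in\mathcal W(f,1)}\operatorname{sgn}(m)\,q^{d\sum_im_i^2/2}\prod_{i}h_{k+m_i}.$$

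The exponents of $q$ are integers, and they are nonnegative when $d>0$. For $\mathsf R$, this is because the $i+dm_i$ form a complete residue system modulo $e$ with the same sum as the $i$, so that $\sum(i+dm_i)^2-\sum i^2$ is a nonnegative multiple of $2e$. Both operators preserve $\varepsilon$. The operator $\mathsf U_{f,0}$ does not depend on $q$.

**1.3.** Let $\beta$ be an element of a finite extension of $F$. We use the critical exponent $k_F$ of [BSS, §1.2], so that $k_F(\gamma)=v_{F[\gamma]}(\gamma)$ when $\gamma$ is minimal.

Put $\gamma_0=\beta$ and $E_i=F[\gamma_i]$. If $\gamma_i$ is minimal, put $\gamma_{i+1}=0$. Otherwise, choose $\gamma_{i+1}\in\operatorname{End}_F(E_i)$ defining a simple stratum equivalent to that of $\gamma_i$ at the critical level $-k_F(\gamma_i)$ [BK, 2.4.1]. The sequence ends with $\gamma_t=0$. For $1\leqslant i\leqslant t$, put
$$e_i=\frac{e(E_{i-1}/F)}{e(E_i/F)},\qquad f_i=\frac{f(E_{i-1}/F)}{f(E_i/F)},\qquad d_i=-k_F(\gamma_{i-1}),\qquad q_i=q^{f(E_i/F)} .$$
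The integers $d_i$ and $e_i$ are coprime (see paragraph 5.1). We define
$$\Phi_i=\mathsf R^{q_i}_{d_i/e_i}\circ\mathsf U^{q_i}_{f_i,d_i},\qquad \Phi_\beta=\Phi_t\circ\dots\circ\Phi_1,$$
with $\Phi_\beta$ the identity if $\beta=0$.

**1.4.** Let $\pi$ be an irreducible representation of $\mathrm{GL}_n(F)$ containing a simple character $\theta\in\mathcal C(\mathfrak A,0,\beta)$. We allow $\beta=0$, in which case $\theta$ is trivial. Transfer $\theta$ to an order whose intersection with the centralizer of $\beta$ is maximal, and let $\kappa$ be a $\beta$-extension there. Then $\mathsf K(\pi)=\operatorname{Hom}_{J^1}(\kappa,\pi)$ is a representation of $\mathrm{GL}_{n/[E_0:F]}(\mathbf k_{E_0})$ [SZ, §5].

**Theorem 1.2.** *We have $g(\pi)=\Phi_\beta(\operatorname{ch}\mathsf K(\pi))$.*

Any irreducible representation is parabolically induced from irreducible representations whose cuspidal supports each involve a single endo-class [Ze], and these contain simple characters [BK2, SS2]. Since $g(\pi_1\times\pi_2)=g(\pi_1)g(\pi_2)$, the theorem gives the germs of all irreducible representations.

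Let $\pi$ be the discrete series representation attached to a segment of length $k$ of cuspidal representations of $\mathrm{GL}_{b[E_0:F]}(F)$. Then $\mathsf K(\pi)$ is a generalized Steinberg representation [SZ], and Green's formula [Gr] gives $\operatorname{ch}\mathsf K(\pi)=\mathsf U_{b,0}(\mathrm{st}_k)$. Hence
$$g(\pi)=\Phi_\beta\circ\mathsf U_{b,0}(\mathrm{st}_k).\tag{1.1}$$
In particular, each $c_\lambda(\pi)$ is an integer polynomial in $q$ depending only on $b$, $k$ and the $(e_i,f_i,d_i)$.

For example, a cuspidal representation of $\mathrm{GL}_3(F)$ of depth $1/3$ has germ
$$h_1^3-(q+2)h_1h_2+(q^2+q+1)h_3,$$
also when $3\mid q$. A cuspidal representation of $\mathrm{GL}_4(F)$ with $t=2$ and $(e_i,f_i,d_i)=(2,1,1)$ for $i=1,2$ has germ
$$h_1^4-2(q+1)h_1^2h_2+q(q+1)h_2^2+(q+1)^2h_1h_3-q(q+1)(q^2+1)h_4,$$
also when $q$ is even.

Write $G_{x,s+}$ for the Moy–Prasad subgroups of $\mathrm{GL}_n(F)$. The explicit numbers $N_g(x,s)$ below are defined in paragraph 2.2.

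**Theorem 1.3.** *Let $\pi$ be any irreducible representation of $\mathrm{GL}_n(F)$. For all $x$ and all $s\geqslant\operatorname{depth}(\pi)$, we have $\dim\pi^{G_{x,s+}}=N_{g(\pi)}(x,s)$. In particular, for every integer $j>\operatorname{depth}(\pi)$,*
$$\dim\pi^{1+\mathfrak p^j\mathrm M_n(\mathcal O)}=\sum_\lambda c_\lambda(\pi)\begin{bmatrix}n\\ \lambda\end{bmatrix}_q q^{(j-1)\sum_{a<b}\lambda_a\lambda_b}.$$

This is a statement about fixed vectors. We make no claim about the set on which the character expansion holds pointwise.

**Theorem 1.4.** *Let $D$ have reduced degree $\delta$, and put $n=m\delta$. Let $\pi$ be a discrete series representation of $\mathrm{GL}_m(D)$ whose endo-class is attached to $\beta$. Write its parametric degree as $b[E_0:F]=n/k$. Then $g(\pi)$ is obtained from $(-1)^{n-m}\,\Phi_\beta\circ\mathsf U_{b,0}(\mathrm{st}_k)$ by replacing $h_j$ by $h_{j/\delta}$ if $\delta\mid j$, and by $0$ otherwise.*

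**1.5.** Give $\mathfrak{gl}_n(F)$ the Haar measure $dX$ for which $\mathrm M_n(\mathcal O)$ has volume $q^{n(n-1)/2}$. Give the space of monic polynomials of degree $n$ the measure $d\chi$ for which the integral ones have volume $1$. For squarefree $\chi$, let $\mu_\chi=dX/d\chi$ be the quotient measure on the orbit with characteristic polynomial $\chi$.

In paragraph 2.5 we define its germ $g(\mu_\chi)\in\Lambda$. The coefficient of $h_\lambda$ is the value of the Shalika germ attached to the Richardson orbit of $\pi_\lambda$.

**Theorem 1.5.** *Let $\beta_1,\dots,\beta_l$ be roots of the irreducible factors of $\chi$. Then $g(\mu_\chi)=\prod_j\Phi_{\beta_j}(h_1)$.*

Comparing with (1.1) removes the tameness hypothesis from Murnaghan's relation: if $\pi$ is cuspidal and $[F[\beta]:F]=n$, then the $c_\lambda(\pi)$ are the Shalika germs at $\beta$.

## 2. Norms and coset systems

In this section, we set up the linear relations used throughout the paper and find their nilpotent solutions.

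**2.1.** Let $V$ be an $F$-vector space of dimension $n$, with $G=\mathrm{GL}(V)$ and $\mathfrak g=\operatorname{End}(V)$. A *norm* $x$ is a left continuous decreasing filtration of $V$ by lattices $V_{x,a}$, $a\in\mathbb R$, with $V_{x,a+1}=\mathfrak pV_{x,a}$. Put
$$\mathfrak g_{x,s}=\{X\mid XV_{x,a}\subseteq V_{x,a+s}\text{ for all }a\},\qquad G_{x,s+}=1+\mathfrak g_{x,s+}\quad(s\geqslant0).$$

The space $\bar V_x=\bigoplus_{a\in\mathbb R/\mathbb Z}V_{x,a}/V_{x,a+}$ is a graded $\mathbf k$-vector space. Its dimensions $m_a$ define a multiset of size $n$ in $\mathbb R/\mathbb Z$, the *type* of $x$. The type determines $x$ up to conjugacy, and we also denote it by $x$. We put
$$\bar G_x=\prod_a\mathrm{GL}_{m_a}(\mathbf k),\qquad \{x\}=\prod_a\prod_{i=1}^{m_a}(q^i-1),\qquad\text{so that}\quad |\bar G_x|=q^{(\dim\bar G_x-n)/2}\{x\}.$$
For the Haar measure of paragraph 1.5, the lattice $\mathfrak g_{x,0}$ has volume $q^{\sum m_a(m_a-1)/2}$.

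A *coset of level $s$* at $x$ is an element $c$ of $\mathfrak g_{x,-s}/\mathfrak g_{x,(-s)+}$. Equivalently, it is an endomorphism of $\bar V_x$ of degree $-s$. It is nilpotent if and only if the eigenvalues of one, hence any, of its elements have valuation $>-s$.

If $(z,s')$ is close enough to $(y,s)$, then
$$\mathfrak g_{y,(-s)+}\subseteq\mathfrak g_{z,(-s')+}\subseteq\mathfrak g_{z,-s'}\subseteq\mathfrak g_{y,-s}.$$
Any flag $(F_i)$ of graded subspaces of $\bar V_y$ comes from some $z$ close to $y$. For this $z$, the lattice $\mathfrak g_{z,-s}$ corresponds to the $c$ with $cF_i\subseteq F_i$, and $\mathfrak g_{z,(-s)+}$ to those with $cF_i\subseteq F_{i-1}$.

**2.2.** For $s\in\mathbb R$ and types $x_1,x_2$, put
$$\langle x_1,x_2\rangle_s=\sum_{a\in x_1,\ b\in x_2}\big(\lfloor s+a-b\rfloor-\lfloor a-b\rfloor\big).$$
Let $\mathcal T_s$ be the algebra of formal sums of symbols $\mathsf X^x$, with product
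$$\mathsf X^{x_1}\mathsf X^{x_2}=q^{\langle x_1,x_2\rangle_s}\mathsf X^{x_1+x_2}.$$
For a representation $\pi$ of finite length (and $s\geqslant0$), and for an invariant Radon measure $\mu$ on $\mathfrak g$, put
$$\nu_s(\pi)=\sum_{|x|=n}\dim\pi^{G_{x,s+}}\frac{\mathsf X^x}{\{x\}},\qquad \nu_s(\mu)=\sum_{|x|=n}\mu(\mathfrak g_{x,-s})\frac{\mathsf X^x}{\{x\}} .$$

Measures are induced as follows. For a subspace $W$ of dimension $n_1$, integrate over the $X$ preserving $W$, using $\mu_1$ on $\operatorname{End}(W)$, $\mu_2$ on $\operatorname{End}(V/W)$ and a Haar measure on $\operatorname{Hom}(V/W,W)$. Then integrate over the Grassmannian, giving its tangent space $\operatorname{Hom}(W,V/W)$ the dual measure for $\psi\circ\operatorname{tr}$. The result is denoted $\mu_1\times\mu_2$.

**Lemma 2.1.** *We have $\nu_s(\pi_1\times\pi_2)=\nu_s(\pi_1)\nu_s(\pi_2)$ and $\nu_s(\mu_1\times\mu_2)=\nu_s(\mu_1)\nu_s(\mu_2)$.*

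*Proof.* Let $s\geqslant0$. Consider the subspaces $W$ such that $x$ induces the types $x_1$ on $W$ and $x_2$ on $V/W$. They form $\{x\}/\{x_1\}\{x_2\}$ orbits under $G_{x,0+}$. Each of these splits into $q^{\langle x_1,x_2\rangle_s}$ orbits under $G_{x,s+}$. Mackey's formula gives the first identity.

A $G_{x,s+}$-orbit is parametrized by the lattice dual to $\mathfrak g_{x,-s}\cap\operatorname{Hom}(V/W,W)$. It therefore contributes $\mu_1(\mathfrak g_{x_1,-s})\mu_2(\mathfrak g_{x_2,-s})$ to $(\mu_1\times\mu_2)(\mathfrak g_{x,-s})$. This gives the second identity, and the case $s<0$ follows by scaling by powers of $\varpi$. ∎

The trivial representation of $\mathrm{GL}_k(F)$ and the Dirac mass at $0$ in $\mathfrak{gl}_k(F)$ both give $\sum_{|x|=k}\mathsf X^x/\{x\}$. These elements commute, because the character of $\pi_\lambda$ does not depend on the order of the parts (for $s<0$, scale). We thus have a ring homomorphism
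$$\nu_s:\Lambda\to\mathcal T_s,\qquad h_k\mapsto\sum_{|x|=k}\mathsf X^x/\{x\},$$
and we write $\nu_s(g)=\sum_xN_g(x,s)\,\mathsf X^x/\{x\}$. If $\mu_\lambda$ is the measure induced from Dirac masses of sizes $\lambda_i$, then $\nu_s(h_\lambda)=\nu_s(\mu_\lambda)$, and this equals $\nu_s(\pi_\lambda)$ for $s\geqslant0$.

The algebra $\mathcal T_0$ is commutative, and
$$\nu_0(\mathbf h(w))=\prod_a\exp_q(w\mathsf X^a).\tag{2.1}$$
Taking logarithms, we see that $\nu_0$ maps the $r$-th power sum to a nonzero multiple of $\sum_a(\mathsf X^a)^r$. Hence $\nu_0$ is injective.

**2.3.** Let $I\subseteq\mathbb R$ be a nonempty interval.

**Definition 2.2.** A *system* on $I$ is a $G$-invariant function $M(x,s;c)$ of a norm $x$, a level $s\in I$ and a coset $c$ of level $s$ at $x$, such that
$$M(z,s';c')=\sum_{c\subseteq c'}M(y,s;c)\tag{2.2}$$
whenever $(z,s')$ is close enough to $(y,s)$. Its *total* is $M(x,s)=\sum_cM(x,s;c)$. It is *nilpotent* if it vanishes on the cosets which are not nilpotent.

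For fixed $x$, the total is right continuous in $s$. An invariant measure defines a system on $\mathbb R$. For $g=\sum c_\lambda h_\lambda$ of degree $n$, let $M_g$ be the system defined by $\sum c_\lambda\mu_\lambda$. It is nilpotent, with total $N_g$.

**Proposition 2.3.** *Every nilpotent system on $I$ is the restriction of $M_g$ for a unique $g$.*

*Proof.* Let $\lambda$ be a partition with $l$ parts, and let $X_\lambda$ be a nilpotent matrix in Jordan form of type $\lambda$. For $(a,s)\in\mathbb R^l\times I$, let $x(a,s)$ be the norm giving the basis vectors of the $i$-th block the weights $a_i,a_i-s,a_i-2s,\dots$. Then $X_\lambda$ defines a coset of level $s$ at $x(a,s)$. By the graded Jordan decomposition, every nilpotent coset of Jordan type $\lambda$ is conjugate to one of these. For a nilpotent system $M$, let $M_\lambda(a,s)$ be its value on this coset.

Suppose that $M$ vanishes on all cosets whose Jordan type strictly dominates $\lambda$. Apply (2.2) to the coset of $X_\lambda$ at a point $(a',s')$ close to $(a,s)$. Each $c$ on the right hand side has $X_\lambda$ as its associated graded map for the filtration defined by $x(a',s')$. So, on each graded piece, the rank of each power of $c$ is at least that of the same power of $X_\lambda$.

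If $c$ is nilpotent and all these ranks are equal, then $c$ is conjugate to the coset of $X_\lambda$. Otherwise $M$ vanishes on $c$. Thus $M_\lambda(a',s')$ is a positive multiple of $M_\lambda(a,s)$. As $\mathbb R^l\times I$ is connected, $M_\lambda$ vanishes everywhere or nowhere.

By descending induction on $\lambda$, a nilpotent system is determined by one value for each $\lambda$, and all these values can be taken at any given level in $I$. The dimension of the space of nilpotent systems is therefore at most the number of partitions of $n$. Moreover, if $M_g$ vanishes on $I$, it vanishes on $\mathbb R$, and then $g=0$ because $\nu_0$ is injective. The result follows by comparing dimensions. ∎

**2.4.** Fix $s$, and consider the nilpotent endomorphisms $c$ of degree $-s$ of a given graded space. The *type* of a graded flag is the sequence of the types of its successive quotients.

**Lemma 2.4.** *Each of the following families spans the space of conjugation invariant functions of $c$:*

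1. *the number of graded flags of a given type with $cF_i\subseteq F_{i-1}$;*
2. *the number of graded flags of a given type with $cF_i\subseteq F_i$.*

*Proof.* Consider the function (1) attached to the type of the flag $(\ker c_0^i)$. It is nonzero at $c_0$. If it is nonzero at $c$, then $\ker c^i$ contains a subspace of the type of $\ker c_0^i$ for each $i$. The types of these kernels determine the conjugacy class, so (1) follows by triangularity.

In the Hall algebra of such endomorphisms, the functions (1) are the products of the characteristic functions $\sigma_x$ of $c=0$, and the functions (2) are the products of the constant functions $1_x$. The kernel of a nilpotent endomorphism of a nonzero space is nonzero. Möbius inversion over its graded subspaces gives
$$\Big(\sum_x(-1)^{|x|}q^{\sum m_a(m_a-1)/2}\sigma_x\Big)\Big(\sum_x1_x\Big)=1 .$$
So the $\sigma_x$ are polynomials in the $1_x$, and (2) follows from (1). ∎

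**Corollary 2.5.** *For every $s$, the map $\nu_s$ is injective on $\Lambda$.*

*Proof.* Suppose $\nu_s(g)=0$, with $g$ homogeneous. By (2.2), the sum of the $M_g(y,s;c)$ over the $c$ preserving any given flag is zero. By Lemma 2.4(2), $M_g$ vanishes at level $s$. Now apply Proposition 2.3 with $I=\{s\}$. ∎

**2.5.** Let $\mu$ be an invariant measure supported on matrices whose eigenvalues have valuation $\geqslant-s_0$. Its system is nilpotent on $(s_0,\infty)$. By Proposition 2.3 and right continuity, there is a unique $g(\mu)\in\Lambda$ such that
$$\nu_s(\mu)=\nu_s(g(\mu))\quad\text{for all }s\geqslant s_0.\tag{2.3}$$
The measure $\mu_\lambda$ is the invariant measure on a nilpotent orbit [Ho]. So, for an orbital measure $\mu$, the coefficients of $g(\mu)$ are those of its Shalika expansion.

For a representation $\pi$, paragraph 1.1 gives $\nu_s(\pi)=\nu_s(g(\pi))$ for large $s$. By Lemma 2.1 and Corollary 2.5, germs of measures and germs of representations are both multiplicative under induction.

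## 3. The slope operators

In this section, we show that the operators of Definition 1.1 describe the passage across one jump. We fix a rational number $s=d/e$ in lowest terms, with $e\geqslant1$.

**3.1.** For $a\in\frac1e\mathbb Z$ and $b\in\frac1e\mathbb Z/\mathbb Z$, put
$$R_{a,b}(w)=\sum_{\substack{\alpha\geqslant0\\ a+\alpha s\equiv b}}(-w)^\alpha q^{\alpha a+s\alpha^2/2}\,h_\alpha .$$
Let $\Delta^{(a)}(w)$ be the determinant of the $e\times e$ matrix with rows $a,a+\frac1e,\dots,a+\frac{e-1}e$, each row being indexed by its class modulo $\mathbb Z$. It is a series in $t=w^e$ with constant term $1$. We have $\Delta^{(a)}(w)=\Delta^{(0)}(q^aw)$.

Write $\Delta_s(t)=\Delta^{(0)}(w)$. Expanding the determinant, with $\alpha_i=k+m_i$ in the $i$-th row, gives
$$\Delta_s(t)=\sum_k(-t)^kq^{dk^2/2+k(e-1)/2}\,\mathsf R^q_{d/e}(h_k).\tag{3.1}$$

Call a type *balanced* if it is invariant under translation by $1/e$. If $x_1$ or $x_2$ is balanced, Hermite's identity gives $\langle x_1,x_2\rangle_s=s|x_1||x_2|$. For $a\in\mathbb R/\frac1e\mathbb Z$, let $[a]$ be the corresponding balanced type of size $e$, and put $C_a=q^{se^2/2}\mathsf X^{[a]}$. These elements are central in $\mathcal T_s$. The monomials in them are the $q^{s|x|^2/2}\mathsf X^x$ with $x$ balanced.

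**Theorem 3.1.** *We have $\nu_s(\Delta_s(t))=\prod_{a\in\mathbb R/\frac1e\mathbb Z}\exp_q(tC_a)$.*

We have $N_{h_\lambda}(x,s+1)=q^{(|x|^2-\sum\lambda_i^2)/2}N_{h_\lambda}(x,s)$. Replacing $s$ by $s+1$ thus multiplies the coefficient of $\mathsf X^x$ on both sides by $q^{|x|^2/2}$. We may therefore assume $s<0$ in the proof, which occupies the next three paragraphs.

**3.2.** The following lemma is related to the enumeration of juggling patterns in [ER]. Its proof uses the familiar least action principle for abelian particle systems.

**Lemma 3.2.** *Let $X$ be uniformly distributed in $\mathfrak g_{x,0}$, and let $j\geqslant0$. The probability that $v(\det X)\leqslant j$ is $\prod_a\prod_{i=1}^{m_a}(1-q^{-j-i})$.*

*Proof.* Choose a basis $b_1,\dots,b_n$ splitting $x$, with $b_l$ of weight $a_l$. The vectors $Xb_l$ are independent and uniform in the $V_{x,a_l}$. Let $a_l+t_l$ be the weight of $Xb_l$ in $V/\langle Xb_1,\dots,Xb_{l-1}\rangle$, for the quotient norm. Then $v(\det X)=\sum t_l$, and the type of the next quotient is obtained by deleting $a_l+t_l$.

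Examining the coordinates of $Xb_l$ in order of increasing weight gives the following model. At each point $a$ of the circle, place a cluster of $m_a$ consecutive sites, with $m_a$ particles just before them. The particles move around the circle one after another. An empty site captures an arriving particle with probability $1-1/q$, and an occupied site lets it pass. The total distance travelled is $v(\det X)$.

Equivalently, give the sites independent thresholds $\ell$ with $\operatorname{Prob}(\ell\geqslant r)=q^{-r}$. A site lets its first $\ell$ visitors pass and captures the next one.

Each cluster emits and absorbs $m_a$ particles. So all arcs between clusters are crossed the same number $J$ of times, and $J=v(\det X)$. The $i$-th site at $a$ is left $J+m_a-i$ times. Thus $J\leqslant j$ implies that $\ell\leqslant j+m_a-i$ at every site.

Conversely, assume these inequalities, and consider the first moment when some site has been left more than $j+m_a-i$ times. That site has had at most $j+m_a-i+1$ visitors, so it has let exactly this number pass and captured none. This contradicts the bound on its threshold. Hence $J\leqslant j$, and the formula follows by independence. ∎

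Let $\Gamma_j(w)=\sum_n\Gamma_{j,n}w^n$, where $\Gamma_{j,n}$ is the germ of $dX$ restricted to the matrices in $\mathfrak{gl}_n(F)$ with integral eigenvalues and $v(\det X)\leqslant j$. By the lemma, this measure gives $\mathfrak g_{x,0}$ the mass $\prod_a(-q^{-j-1})^{m_a}(q^{j+1};q)_{m_a}$. By (2.1), (2.3) and the injectivity of $\nu_0$, we get
$$\Gamma_j(w)=\mathbf h(q^{-j-1}w)/\mathbf h(w).\tag{3.2}$$

**3.3.** We work in $\Lambda((u^{-1}))[[w]]$, where $wu=q\,uw$. For a rational $\sigma\leqslant0$, let $Z_{\sigma,n}$ be the germ of $dX$ restricted to the matrices all of whose eigenvalues have valuation $-\sigma$. Put $Z_\sigma=\sum_nZ_{\sigma,n}u^{\sigma n}w^n$, the sum being over the $n$ with $\sigma n\in\mathbb Z$.

**Lemma 3.3.** *With the factors in order of increasing $\sigma$, we have*
$$\prod_{\sigma\leqslant0}Z_\sigma=(u-1)\,\mathbf h(w)\,(u-1)^{-1}\,\mathbf h(w)^{-1}.$$

*Proof.* An invertible matrix preserves a unique flag on whose successive quotients its eigenvalues have constant valuations $-\sigma_1>-\sigma_2>\cdots$. Let $n_i$ be the dimensions of these quotients.

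The map forgetting the flag has as Jacobian the product of the absolute values of the resultants of the blocks, namely $\prod_{i<i'}q^{\sigma_{i'}n_in_{i'}}$. So, on this stratum, $dX$ is this number times the induced measure. (To check the normalization, use $\mathfrak g_{x,0}$ with $x$ a sum of norms of disjoint types.) The same power of $q$ arises on putting $\prod_iu^{\sigma_in_i}w^{n_i}$ in the form $u^jw^n$.

The left hand side is therefore the generating series of the germs of $dX$ on matrices with integral eigenvalues, weighted by $u^{-v(\det X)}$. That is, it equals $(1-u^{-1})\sum_{j\geqslant0}u^{-j}\Gamma_j(w)$. Now use (3.2) and the relation $u^{-j}\mathbf h(q^{-j-1}w)=u\,\mathbf h(w)\,u^{-j-1}$. ∎

**3.4.** *Proof of Theorem 3.1.* Write the product in Lemma 3.3 as $\Pi_-Z_s\Pi_+$, and put
$$L=\Pi_-^{-1}(u-1)=Z_s\,\Pi_+\,\mathbf h(w)\,(u-1)\,\mathbf h(w)^{-1}.\tag{3.3}$$
Give $u^jw^n$ the weight $\tau=j-sn$. The nonconstant terms of $\Pi_-$ have negative weight. Those of $\Pi_+$ and $\mathbf h(w)$ have positive weight, since $s<0$.

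The first expression for $L$ shows that its weights are $\leqslant1$, and that its part of weight $1$ is $u$. The second shows that its weights are $\geqslant0$, and that its part of weight $0$ is $-Z_s$.

Let $u$ act on $\Lambda[[w]]$ by $w\mapsto q^{-1}w$. As $u-1$ kills $1$, equation (3.3) shows that $L$ kills $\mathbf h(w)$. The monomial $u^jw^n$ sends $w^\alpha$ to $q^{-j(n+\alpha)}w^{n+\alpha}$, and
$$-j(n+\alpha)=-\tfrac s2(n+\alpha)^2+\big(\tfrac s2\alpha^2-\tau\alpha\big)-\big(\tau n+\tfrac s2n^2\big).$$
Write $L=\sum L_{n,j}u^jw^n$, and put $L_\tau(w)=\sum_{j-sn=\tau}L_{n,j}\,q^{-\tau n-sn^2/2}w^n$. Multiply the coefficient of $w^N$ in the equation $L\cdot\mathbf h(w)=0$ by $q^{sN^2/2}$, and sort the terms by the class $b$ of $sN$ modulo $\mathbb Z$. We obtain
$$\sum_{\tau=0,\frac1e,\dots,1}L_\tau(w)R_{-\tau,b}(w)=0\qquad\text{for all }b .$$
Here $L_1=1$ and $L_0=-Z(w)$, where $Z(w)=\sum_nq^{-sn^2/2}Z_{s,n}w^n$.

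Substituting this relation for the row $-1$ of $\Delta^{(-1)}$ gives $\Delta^{(-1)}=Z\cdot\Delta^{(-1+1/e)}$. Replacing $w$ by $qw$, we get
$$\Delta_s(t)=Z(qw)\,\Delta_s(qt).\tag{3.4}$$

By (2.3), $N_{Z_{s,n}}(x,s)$ is the volume of the set of $X\in\mathfrak g_{x,-s}$ whose coset is invertible. This is zero unless $x$ is balanced. In the balanced case it is
$$\operatorname{vol}(\mathfrak g_{x,-s})\prod_a\prod_{i=1}^{m_a}(1-q^{-i})=q^{sn^2-n}\{x\}.$$
Thus $\nu_s(Z(qw))=\prod_a(1-tC_a)^{-1}$. The image of (3.4) under $\nu_s$ has a unique solution with constant term $1$, and this solution is $\prod_a\exp_q(tC_a)$. ∎

**3.5.** Let $f\geqslant1$ and $\Phi=\mathsf R^q_{d/e}\circ\mathsf U^q_{f,d}$. Primes will denote objects attached to a local field with residue field $\mathbf k'$ of cardinality $q^f$. To a type $x'$ of size $n'$, with multiplicities $m'_a$, attach the balanced type $\iota(x')$ of size $efn'$ which has multiplicity $fm'_{ea}$ at $a$.

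**Corollary 3.4.** *There is a constant $C>0$, depending only on $n',d,e,f,q$, such that, for every $g\in\Lambda$ of degree $n'$,*
$$\frac{N_{\Phi(g)}(\iota(x'),s)}{\{\iota(x')\}}=C\,\frac{N'_g(x',d)}{\{x'\}'},$$
*and $N_{\Phi(g)}(x,s)=0$ if $x$ is not of the form $\iota(x')$.*

*Proof.* The product $\prod_{\zeta^f=1}\Delta_s(\zeta t)$ is a circulant determinant. Expanding it and using (3.1), we find
$$\prod_{\zeta^f=1}\Delta_s(\zeta t)=\sum_k(-t^f)^k\,q^{fdk^2/2+fk(e-1)/2}\,\Phi(h_k).$$
By Theorem 3.1, its image under $\nu_s$ is $\prod_a\exp_{q^f}(t^fC_a^f)$. The same theorem, for the primed field and the integer slope $d$, says that
$$\nu'_d\Big(\sum_k(-t)^kq^{fdk^2/2}h_k\Big)=\prod_a\exp_{q^f}(tC'_a).$$
Let $T$ be the ring homomorphism $\mathcal T'_d\to\mathcal T_s$ sending $C'_{ea}$ to $q^{-f(e-1)/2}C_a^f$. Then $\nu_s\circ\Phi$ and $T\circ\nu_d'$ agree on each $h_k$, hence on $\Lambda$. Finally, $T$ maps $\mathsf X'^{x'}$ to $\mathsf X^{\iota(x')}$ times a positive constant depending only on $|x'|$. ∎

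**3.6.** Let $P\neq T$ be a monic irreducible polynomial of degree $f$ in $\mathbf k[T]$. Say that a coset $c$ of level $s$ is *of class $P$* if $P(\varpi^dc^e)$ is nilpotent, and *$P$-semisimple* if $P(\varpi^dc^e)=0$.

Restrict to one degree in each class modulo $\frac1e\mathbb Z$, and take the Jordan decomposition of $\varpi^dc^e$. This identifies the category of pairs $(\bar V,c)$ of class $P$ with that of graded $\mathbf k'$-spaces equipped with a nilpotent endomorphism of degree $0$. We view the latter as nilpotent primed cosets of level $d$. The type $\iota(x')$ corresponds to $x'$, and the $P$-semisimple cosets correspond to $0$. For $x=\iota(x')$, put
$$\rho(x)=q^{(f\dim\bar G'_{x'}-\dim\bar G_x)/2}.$$

**Proposition 3.5.** *Let $M$ be a system which, at level $s$, is supported on cosets of class $P$. Suppose that $M(x,s;c)=\rho(x)M'_g(x',d;0)$ whenever $x=\iota(x')$ and $c$ is $P$-semisimple. Then $M(\cdot,s)$ is $N_{\Phi(g)}(\cdot,s)$ times a positive constant independent of $g$.*

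*Proof.* Let $y=\iota(y')$. Fix a type of graded flag in $\bar V'_{y'}$, and its image under $\iota$. Let $z'$ and $z$ be corresponding norms close to $y'$ and $y$, with $z=\iota(z')$. Let $\bar U'$ and $\bar U$ be the unipotent radicals of the stabilizers of such flags in $\bar G'_{y'}$ and $\bar G_y$.

Let $n(c)$ be the number of $c$-stable flags of this type on whose quotients $c$ is $P$-semisimple. Under the equivalence, $n(c)$ is a function $n(c')$ as in Lemma 2.4(1). There are $|\bar G_y|/|\bar G_z||\bar U|$ flags of this type, and $|\bar G_z|/|\bar G'_{z'}|$ $P$-semisimple cosets at $z$. So (2.2) gives
$$\sum_cn(c)M(y,s;c)=\frac{|\bar G_y|\,\rho(z)}{|\bar U|\,|\bar G'_{z'}|}M'_g(z',d;0),$$
$$\sum_{c'}n(c')M'_g(y',d;c')=\frac{|\bar G'_{y'}|}{|\bar U'|\,|\bar G'_{z'}|}M'_g(z',d;0).$$
We have $\rho(y)=\rho(z)|\bar U'|/|\bar U|$. So the first sum is the second multiplied by $\rho(y)|\bar G_y|/|\bar G'_{y'}|$, whatever the type of flag. This factor is a constant times $\{y\}/\{y'\}'$.

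By Lemma 2.4(1), the constant function $1$ is a linear combination of the functions $n$. Hence $M(y,s)$ is the same factor times $N'_g(y',d)$. If $y$ is not of the form $\iota(y')$, there is no coset of class $P$ at $y$, and $M(y,s)=0$. We conclude by Corollary 3.4. ∎

## 4. The system attached to a simple character

In this section, we attach to a representation and a simple character a system for the centralizer of the underlying stratum.

**4.1.** Let $\gamma\in\mathfrak g$ generate a field $E$, with centralizer $B$. Put $r=-k_F(\gamma)/e(E/F)$, with $r=\infty$ if $\gamma=0$, and assume $r>0$. We consider the norms $x$ normalized by $E^\times$, and put $\mathfrak b_{x,s}=B\cap\mathfrak g_{x,s}$. After multiplying all indices by $e(E/F)$, these are the norms on $V$ as an $E$-vector space. This is how we apply sections 2 and 3 to $B$.

Rational norms are lattice sequences. Only finitely many rational linear inequalities in $(x,s)$ enter into any statement below, so the real case reduces to the rational one.

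For $s>0$, write $H_{x,s}$ and $J_{x,s}$ for the intersections of $H^1(\gamma,x)$ and $J^1(\gamma,x)$ with $1+\mathfrak g_{x,s}$. We use the following properties of simple characters. For hereditary orders they are in [BK, §§3.1–3.3, 3.6], and for lattice sequences in [St, §3] and [SS, §2].

**(F1)** Given finitely many norms in one apartment of $B$, choose a defining sequence for $\gamma$ commuting with that apartment's split $F$-torus. Let $B=B^{(0)},B^{(1)},\dots$ be its centralizers and $r=r^{(0)}<r^{(1)}<\cdots$ its critical levels. Then
$$J_{x,s}=1+\mathfrak b_{x,s}+\sum_{j\geqslant1}\mathfrak b^{(j)}_{x,\max(s,\,r^{(j-1)}/2)},$$
and $H_{x,s}$ is given by the same formula with $(r^{(j-1)}/2)+$ in place of $r^{(j-1)}/2$. Both groups meet $B$ in $1+\mathfrak b_{x,s}$. In particular, $H_{y,s+}\subseteq H_{z,s'}\subseteq J_{y,s}$ for $(z,s')$ close to $(y,s)$.

**(F2)** Simple characters $\theta_x$ and $\theta_y$ of the same level are transfers of each other if and only if they agree on the intersection of their domains. Transfer commutes with conjugation by $B^\times$.

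**(F3)** Let $0<s<r$, and let $\theta_x$ be a simple character of $H_{x,s+}$. There is a group $S_{x,s}=1+\mathfrak m$ normalizing $\theta_x$ such that $[S_{x,s},J_{x,s}]\subseteq H_{x,s+}$. The bimultiplicative pairing $(u,j)\mapsto\theta_x([u,j])$ on $S_{x,s}\times J_{x,s}$ has right kernel $H_{x,s+}(1+\mathfrak b_{x,s})$.

Here $S_{x,s}$ is the group occurring in the intertwining formula [BK, 3.3.2]. The last assertion combines two results of [BK]. By the commutator formulae of §3.2 there, the characters of $J_{x,s}$ given by the pairing are the $1+b\mapsto\psi(\operatorname{tr}((\gamma a-a\gamma)b))$ with $a\in\mathfrak m$. By the exact sequence (3.1.16) there, the annihilator of $\{\gamma a-a\gamma\mid a\in\mathfrak m\}$ is $B+(H_{x,s+}-1)$.

**(F4)** If $\theta_x$ and $\theta_y$ are simple characters of $H_{x,s+}$ and $H_{y,s+}$ which are transfers of each other, the set of elements of $G$ intertwining them is $S_{x,s}B^\times S_{y,s}$. (For distinct $x$ and $y$, see [KSS, §9].)

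When $B=\mathfrak g$, these statements are trivial.

**4.2.** Let $0\leqslant s_0<r$. Let $(\theta_x)$ be a family of simple characters related by transfer. If $s_0>0$, they are defined on $H_{x,s_0}$, and we put $I=[s_0,r)$. If $s_0=0$, they are defined on $H_{x,0+}$, and we put $I=(0,r)$.

Fix a level one character $\psi_E$ of $E$. For $s\in I$, a coset $c$ of level $s$ in $B$ defines the character $\psi_c(1+b)=\psi_E(\operatorname{tr}_{B/E}(cb))$ of $1+\mathfrak b_{x,s}$. Let $\theta_{x,c}$ be the character of $H_{x,s+}(1+\mathfrak b_{x,s})$ equal to $\theta_x$ on the first factor and to $\theta_x\psi_c$ on the second.

Fix Haar measures on $G$ and $B^\times$, and let $\pi$ be an irreducible representation of $G$. Writing $\pi^\vartheta$ for the $\vartheta$-isotypic subspace, we define
$$M(x,s;c)=\frac{\operatorname{vol}H_{x,s+}}{\operatorname{vol}(1+\mathfrak b_{x,s+})}\ \dim\pi^{\theta_{x,c}}.\tag{4.1}$$

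**Lemma 4.1.** *Let $H'$ be a group with $H_{x,s+}\subseteq H'\subseteq J_{x,s}$, and let $\vartheta$ be a character of $H'$ extending $\theta_x|H_{x,s+}$. Put $H''=H_{x,s+}(H'\cap B)$. The $S_{x,s}$-conjugates of $\vartheta$ are exactly the characters of $H'$ which agree with $\vartheta$ on $H''$. Consequently,*
$$\frac{\operatorname{vol}H'}{\operatorname{vol}(H'\cap B)}\dim\pi^\vartheta=\frac{\operatorname{vol}H_{x,s+}}{\operatorname{vol}(1+\mathfrak b_{x,s+})}\dim\pi^{\vartheta|H''}.$$

*Proof.* By (F3), the group $S_{x,s}$ normalizes $H'$. It multiplies $\vartheta$ by the characters $\theta_x([u,\cdot\,])$ of the abelian group $H'/H_{x,s+}$. These form a group with common kernel $H''$, so they are all the characters of $H'/H''$. Thus $\pi^{\vartheta|H''}$ is a sum of $[H':H'']$ isotypic spaces of equal dimension. ∎

**Proposition 4.2.** *The function $M$ is a system for $B$ on $I$.*

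*Proof.* Invariance under $B^\times$ follows from (F2). Let $(z,s')$ be close to $(y,s)$, and let $c'$ be a coset of level $s'$ at $z$. Choose an extension $\vartheta$ of $\theta_{z,c'}$ to $H'=H_{z,s'}$. By Lemma 4.1 at $(z,s')$, we have
$$M(z,s';c')=\frac{\operatorname{vol}H'}{\operatorname{vol}(H'\cap B)}\dim\pi^\vartheta .$$
By (F1) and (F2), Lemma 4.1 also applies to $(H',\vartheta)$ at $(y,s)$. The restriction of $\vartheta$ to $H_{y,s+}(1+\mathfrak b_{z,s'})$ is equal to $\theta_y$ on the first factor and to $\theta_y\psi_{c'}$ on the second. Its isotypic space is the direct sum of the $\pi^{\theta_{y,c}}$ for $c\subseteq c'$. This is (2.2). ∎

**Proposition 4.3.** *Suppose that $M(x,s;c)$ and $M(y,s;c')$ are nonzero. Then $c$ meets a $B^\times$-conjugate of $c'$. In particular, if one of these cosets is nilpotent, or of class $P$, then so is the other.*

*Proof.* As $\pi$ is irreducible, some element of $G$ intertwines $\theta_{x,c}$ and $\theta_{y,c'}$. By (F4), it lies in $S_{x,s}B^\times S_{y,s}$. By (F3), the groups $S_{x,s}$ and $S_{y,s}$ normalize $\theta_{x,c}$ and $\theta_{y,c'}$ respectively. So these characters are intertwined by some $b\in B^\times$.

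By (F2), $b$ also intertwines $\theta_x$ and $\theta_y$. Hence it intertwines $\psi_c$ and $\psi_{c'}$, which means that $c$ meets $bc'b^{-1}$. Being nilpotent, or of class $P$, can be read from the characteristic polynomial of any element of the coset. ∎

## 5. Proofs of the main results

In this section, a *constant* is a positive real number which depends neither on the representation nor on the norm.

**5.1.** Let $\pi$, $\theta$ and $\beta$ be as in paragraph 1.4. Regard $V$ as an $E_0$-vector space. For each $i<t$, write it as a sum of copies of $E_i$, and let $\gamma_{i+1}$ act diagonally. Let $B_i$ be the centralizer of $\gamma_i$. Put $r_i=-k_F(\gamma_i)/e(E_i/F)$, with $r_{-1}=0$ and $r_t=\infty$. These numbers increase with $i$, and $r_{t-1}$ is the depth of $\pi$.

The direct sums $x$ of translates of the standard norm on $E_{i-1}$ form an apartment of $B_{i-1}$, and they are normalized by $E_i^\times$. Let $x$ be such a norm and $s=r_{i-1}$. We use two further facts from [BK, 2.2.8, 2.4.1, 3.2.3].

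- The groups $H_{x,s}$ for $\gamma_{i-1}$ and $\gamma_i$ coincide. Their simple characters correspond under multiplication by the character $1+X\mapsto\psi(\operatorname{tr}((\gamma_{i-1}-\gamma_i)X))$.
- The restriction of this character to $B_i$ is $\psi_{c_i}$, where $c_i$ is the coset of an element minimal over $E_i$. This element generates an extension of $E_i$ with ramification index $e_i$ and residue degree $f_i$.

In the normalization of $E_i$, the level $s$ is therefore $d_i/e_i$, in lowest terms. The coset $c_i$ is $P_i$-semisimple, for a polynomial $P_i$ of degree $f_i$ independent of $x$. If $x$ has type $x'$ over $E_{i-1}$, then it has type $\iota(x')$ over $E_i$.

We start from the family of transfers of $\theta$, and define a family for each $\gamma_i$ in turn. Given the family for $\gamma_{i-1}$, restrict it to the groups $H_{x,r_{i-1}}$ with $x$ in the apartment above, and divide by the character just described. By (F2), the resulting simple characters for $\gamma_i$ are related by transfer, so they define a family on all the norms for $B_i$.

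Let $M_i$ be the corresponding system (4.1), with $s_0=r_{i-1}$. The representation $\pi$ contains a member of the $i$-th family at every level $s>r_{i-1}$, so $M_i(x,s;0)\neq0$ for some $x$. By Proposition 4.3, $M_i$ is nilpotent on $(r_{i-1},r_i)$. By Proposition 2.3, it agrees there with the system attached to some $g_i\in\Lambda$.

We take the same Haar measure on $B_t^\times=G$ as on $G$. The total of $M_t$ is then $\dim\pi^{G_{x,s+}}$, so that
$$g_t=g(\pi).\tag{5.1}$$

**Lemma 5.1.** *Up to a constant, $g_0=\operatorname{ch}\mathsf K(\pi)$.*

*Proof.* Let $x$ be the norm given by an $\mathcal O_{E_0}$-lattice chain, and let $\eta_x$ be the Heisenberg representation of $J_{x,0+}$ containing $\theta_x$. For small $s>0$, we have
$$M_0(x,s)=\frac{\dim\eta_x\cdot\operatorname{vol}H_{x,0+}}{\operatorname{vol}(1+\mathfrak b_{x,0+})}\ \dim\operatorname{Hom}_{J_{x,0+}}(\eta_x,\pi).$$
The first factor is independent of $x$, by [BK, 5.1.2] and the equality $(\dim\eta_x)^2=[J_{x,0+}:H_{x,0+}]$. The second is the dimension of the invariants in $\mathsf K(\pi)$ of the unipotent radical of the parabolic subgroup defined by $x$ ([BK, §§5.1–5.2], [SZ, §5]). By the definition of $\operatorname{ch}$, this is the coefficient $N_{\operatorname{ch}\mathsf K(\pi)}(x,0)$, computed over $E_0$.

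At level $0$, these coefficients depend only on the multiplicities of $x$, and all multiplicities are realized by chains. The lemma follows from right continuity and the injectivity of $\nu_0$. ∎

**Lemma 5.2.** *For $1\leqslant i\leqslant t$, we have $g_i=\Phi_i(g_{i-1})$ up to a constant.*

*Proof.* Let $s=r_{i-1}$, and let $x$ be in the apartment above. Let $\vartheta$ be the restriction to $H_{x,s}$ of the character of the $(i-1)$-th family. Write $\mathfrak b$ and $\mathfrak b'$ for the lattices in $B_i$ and $B_{i-1}$. By Lemma 4.1,
$$M_i(x,s;c_i)=\frac{\operatorname{vol}H_{x,s}}{\operatorname{vol}(1+\mathfrak b_{x,s})}\dim\pi^\vartheta .$$
For $s'$ slightly less than $s$, the group $H_{x,s'+}$ attached to $\gamma_{i-1}$ is $H_{x,s}$. Hence
$$\frac{\operatorname{vol}H_{x,s}}{\operatorname{vol}(1+\mathfrak b'_{x,s})}\dim\pi^\vartheta=M_{i-1}(x,s')=M'_{g_{i-1}}(x',d_i;0),$$
where primes refer to $E_{i-1}$.

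The type of $x$ over $E_i$ is balanced, so $[\mathfrak b_{x,0}:\mathfrak b_{x,s}]$ is constant. The level $s$ is integral over $E_{i-1}$, so $[\mathfrak b'_{x,0}:\mathfrak b'_{x,s}]$ is also constant. By the volume formula of paragraph 2.1, the ratio $\operatorname{vol}(1+\mathfrak b'_{x,s})/\operatorname{vol}(1+\mathfrak b_{x,s})$ is thus a constant times $\rho(x)$, computed over $E_i$.

Every $P_i$-semisimple coset is conjugate under $B_i^\times$ to one of the pairs $(x,c_i)$. At least one of the $M_i(x,s;c_i)$ is nonzero, so Proposition 4.3 shows that, at level $s$, the system $M_i$ is supported on cosets of class $P_i$.

Proposition 3.5 now applies. Up to a constant, the total of $M_i$ at level $s$ is that attached to $\Phi_i(g_{i-1})$. By right continuity, it is also that attached to $g_i$. We conclude by Corollary 2.5. ∎

**5.2.** *Proof of Theorem 1.2.* By (5.1) and the two lemmas, $g(\pi)=C\,\Phi_\beta(\operatorname{ch}\mathsf K(\pi))$ for a constant $C$. To find $C$, take for $\pi$ a cuspidal representation containing a transfer of $\theta$. Then $\varepsilon(g(\pi))=1$. The representation $\mathsf K(\pi)$ is irreducible and cuspidal, so its $\operatorname{ch}$ is of the form $\mathsf U_{b,0}(h_1)$, on which $\varepsilon$ takes the value $1$. As $\Phi_\beta$ preserves $\varepsilon$, we get $C=1$. ∎

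*Proof of Theorem 1.3.* Suppose that $\pi$ contains a simple character. The total of $M_t$ is $N_{g(\pi)}$ on $(r_{t-1},\infty)$, and the equality extends to $s=r_{t-1}$ by right continuity. The general case follows from Lemma 2.1. For the last formula, take for $x$ the standard lattice, and take $s$ slightly less than $j$. ∎

*Proof of Theorem 1.4.* Let $\pi^*$ be the Jacquet–Langlands transfer of $\pi$ to $\mathrm{GL}_n(F)$. It has the same endo-class as $\pi$ [Do] and the same parametric degree [BH2], so its germ is given by (1.1).

The characters of $\pi$ and $(-1)^{n-m}\pi^*$ agree on all matching regular elements [DKV, Ba]. On such elements, the character of $\pi_\lambda$ is that of $\pi_{\lambda/\delta}$ if $\delta$ divides every part of $\lambda$, and is zero otherwise. The result follows, as in [Pr] and [HV]. ∎

**5.3.** *Proof of Theorem 1.5.* We first show that $\varepsilon(g(\mu_\chi))=1$. Let $x$ be the standard lattice, $s$ a large integer and $c$ a regular nilpotent coset of level $s$. For $\lambda\neq(1^n)$, the measure $\mu_\lambda$ is supported on matrices with $X^{n-1}=0$, so it vanishes on $c$. Thus $\varepsilon(g(\mu_\chi))$ is a fixed multiple of $\mu_\chi(c)$.

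The characteristic polynomial map is smooth over $\mathcal O$ at a regular nilpotent matrix. It therefore sends Haar measure on $c$ to a Haar measure on the set of polynomials whose $i$-th coefficient lies in $\mathfrak p^{1-is}$ for all $i$. Since $s$ is arbitrarily large, $\varepsilon(g(\mu_\chi))$ does not depend on $\chi$. Integrating over the integral polynomials, and letting $j\to\infty$ in (3.2), shows that its value is $\varepsilon(\mathrm{st}_n)=1$.

For coprime $\chi_1$ and $\chi_2$, the measures $\mu_{\chi_1\chi_2}$ and $\mu_{\chi_1}\times\mu_{\chi_2}$ are invariant measures on the same orbit, and $\varepsilon$ is $1$ on both germs. So they are equal. We may therefore assume that $\chi$ is irreducible, with root $\beta\in\mathfrak g$.

For $Y\in\mathfrak g$, write $\psi_Y(1+X)=\psi(\operatorname{tr}(YX))$. At levels $s$ greater than half of $-v(\beta)$, we have $H_{x,s}=1+\mathfrak g_{x,s}$, and the simple character attached to $\gamma_i$ is $\psi_{\gamma_i}$. The characters occurring in section 4 are then of the form $\psi_Y$ on groups $1+\mathfrak l$ with $\mathfrak l$ a lattice, so they correspond to cosets $Y+\mathfrak l^\perp$.

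Replace $\dim\pi^\vartheta$ by the $\mu_\chi$-measure of the coset corresponding to $\vartheta$, and replace the volumes of groups by the volumes of the corresponding lattices. The proofs in section 4 and of Lemma 5.2 use only three properties of $\dim\pi^\vartheta$:

- it is invariant under conjugation;
- it is additive over the extensions of $\vartheta$;
- any two characters for which it is nonzero intertwine.

All three hold for $\mu_\chi$, the last because $\mu_\chi$ is supported on a single orbit.

In this form, the statements concern only cosets of lattices, and they are invariant under multiplication by powers of $\varpi$. Such a scaling moves any bounded range of levels above half of $-v(\beta)$. So the statements hold for every $\beta$, at all the levels we need.

We obtain germs $g_i$ with $g_t=g(\mu_\chi)$, and with $g_i$ proportional to $\Phi_i(g_{i-1})$. Since $B_0=F[\beta]$, the germ $g_0$ is a multiple of $h_1$. Thus $g(\mu_\chi)$ is a multiple of $\Phi_\beta(h_1)$, and applying $\varepsilon$ shows that they are equal. ∎

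## References

[Ba] A. I. Badulescu, *Correspondance de Jacquet–Langlands pour les corps locaux de caractéristique non nulle*, Ann. Sci. École Norm. Sup. 35 (2002).

[BH] C. J. Bushnell, G. Henniart, *Local tame lifting for GL(N). I: simple characters*, Publ. Math. IHÉS 83 (1996).

[BH2] C. J. Bushnell, G. Henniart, *The essentially tame Jacquet–Langlands correspondence*, Pure Appl. Math. Q. 7 (2011).

[BK] C. J. Bushnell, P. C. Kutzko, *The admissible dual of GL(N) via compact open subgroups*, Ann. of Math. Studies 129 (1993).

[BK2] C. J. Bushnell, P. C. Kutzko, *Semisimple types in GL_n*, Compositio Math. 119 (1999).

[BSS] P. Broussous, V. Sécherre, S. Stevens, *Smooth representations of GL_m(D), V: Endo-classes*, Doc. Math. 17 (2012).

[DB] S. DeBacker, *Homogeneity results for invariant distributions of a reductive p-adic group*, Ann. Sci. École Norm. Sup. 35 (2002).

[DKV] P. Deligne, D. Kazhdan, M.-F. Vignéras, *Représentations des algèbres centrales simples p-adiques*, in Représentations des groupes réductifs sur un corps local, Hermann (1984).

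[Do] A. Dotto, *The inertial Jacquet–Langlands correspondence*, J. reine angew. Math. 784 (2022).

[ER] R. Ehrenborg, M. Readdy, *Juggling and applications to q-analogues*, Discrete Math. 157 (1996).

[Gr] J. A. Green, *The characters of the finite general linear groups*, Trans. Amer. Math. Soc. 80 (1955).

[Ho] R. Howe, *The Fourier transform and germs of characters (case of GL_n over a p-adic field)*, Math. Ann. 208 (1974).

[HV] G. Henniart, M.-F. Vignéras, *Representations of GL_n(D) near the identity*, Proc. London Math. Soc. (2024).

[KSS] R. Kurinczuk, D. Skodlerack, S. Stevens, *Endo-parameters for p-adic classical groups*, Invent. Math. 223 (2021).

[KT] O. Kivinen, C.-C. Tsai, *Shalika germs for tamely ramified elements in GL_n*, preprint (2022).

[Mu] F. Murnaghan, *Local character expansions and Shalika germs for GL(n)*, Math. Ann. 304 (1996).

[Pr] D. Prasad, *Comparison of germ expansion on inner forms of GL(n)*, Manuscripta Math. 102 (2000).

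[Ro] F. Rodier, *Modèle de Whittaker et caractères de représentations*, Lecture Notes in Math. 466 (1975).

[SiZ] A. Silberger, E.-W. Zink, *The formal degree of discrete series representations of central simple algebras over p-adic fields*, Max-Planck-Institut preprint (1996).

[SS] V. Sécherre, S. Stevens, *Représentations lisses de GL_m(D), IV : représentations supercuspidales*, J. Inst. Math. Jussieu 7 (2008).

[SS2] V. Sécherre, S. Stevens, *Block decomposition of the category of ℓ-modular smooth representations of GL_n(F) and its inner forms*, Ann. Sci. École Norm. Sup. 49 (2016).

[St] S. Stevens, *Semisimple characters for p-adic classical groups*, Duke Math. J. 127 (2005).

[SZ] P. Schneider, E.-W. Zink, *K-types for the tempered components of a p-adic general linear group*, J. reine angew. Math. 517 (1999).

[Wa] J.-L. Waldspurger, *Sur les germes de Shalika pour les groupes linéaires*, Math. Ann. 284 (1989).

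[Ze] A. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. École Norm. Sup. 13 (1980).
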